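# Local–Global Compatibility Away from ℓ and Multiplicities for Shimura Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Buzzard–Diamond–Jarvis local–global compatibility conjecture at all places not dividing $\ell$, for Shimura curves and Shimura sets over totally real fields. The prime $\ell$ is arbitrary, and the Galois representation need only be irreducible and modular. This extends Manning's multiplicity $2^k$ theorem to a formula valid at every level, and gives the whole conjecture over $\mathbb Q$. The proof rests on the bad reduction of Shimura curves and uses no patching.

## 1. Introduction

### 1.1. Overview and statement of main result

Let $F$ be a totally real field, $\ell$ a prime, $\mathbb F=\overline{\mathbb F}_\ell$, and $\bar\rho:G_F\to \mathrm{GL}_2(\mathbb F)$ a continuous irreducible representation. Let $D/F$ be a quaternion algebra split at no more than one real place. The $\bar\rho$-part of the mod $\ell$ cohomology of the associated tower of curves or finite sets is a representation $\pi^D$ of $D^\times(\mathbb A_f)$, defined in §1.5. The multiplicity of $\bar\rho$ at level $K$ is $\nu^D(K)=\dim(\pi^D)^K$. We call $\bar\rho$ *modular* if $\pi^D\neq0$ for some $D$.

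Manning [Man] proved that this multiplicity is $2^k$ at the minimal level. He assumes that $\ell$ is odd, unramified in $F$ and prime to the discriminant $\mathfrak D$ of $D$. He also requires finite flatness at $\ell$, the Taylor–Wiles condition, the absence of vexing primes, and $\mathrm{Nm}(v)\not\equiv-1 \pmod \ell$ for $v\mid\mathfrak D$. His theorem is one numerical consequence of [BDJ, Conjecture 4.7], which predicts the structure of all of $\pi^D$. We prove that conjecture away from $\ell$, with none of these hypotheses.

**Theorem 1.1.** *Let $\ell$ be any prime and let $\bar\rho$ be irreducible and modular. For every $D$ there is an isomorphism*
$$\pi^D\;\cong\;\pi_\ell\otimes\bigotimes_{v\nmid\ell}{}'\,\pi_v^{D}.$$
*Here $\pi^D_v$ is the Buzzard–Diamond–Jarvis local factor attached to $\bar\rho|_{G_v}$, recalled in §2.3. The factor $\pi_\ell$ is a nonzero admissible representation of $(D\otimes\mathbb Q_\ell)^\times$ which depends only on $\bar\rho$ and $D\otimes\mathbb Q_\ell$.*

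**Corollary 1.2.** *Let $K=K_\ell\prod_{v\nmid \ell}K_v$ be compact open. Then $\nu^D(K)=\dim\pi_\ell^{K_\ell}\prod_{v\nmid\ell}\dim(\pi_v^D)^{K_v}$. If $K_v$ is maximal and $\bar\rho$ is Steinberg at each $v\mid\mathfrak D$ prime to $\ell$, then*
$$\nu^D(K)=2^k\cdot\dim\pi_\ell^{K_\ell}\cdot\prod_{v\nmid\ell\mathfrak D}\dim(\pi^D_v)^{K_v},$$
*where $k$ counts the places $v\mid\mathfrak D$, $v\nmid\ell$, at which $\bar\rho$ is unramified and $\bar\rho(\mathrm{Frob}_v)^2$ is scalar.*

Since $\pi_\ell$ is shared by all algebras with the same behaviour above $\ell$, multiplicity one for a single algebra and level gives $\dim\pi_\ell^{K_\ell}=1$ for all of them. For example, suppose that $\ell$ and $\bar\rho$ satisfy Manning's hypotheses and that $K_\ell$ is hyperspecial. His theorem for $\mathfrak D=1$ then gives $\dim\pi_\ell^{K_\ell}=1$. So Corollary 1.2 gives the exact multiplicity at every level prime to $\ell$, for every $\mathfrak D$ prime to $\ell$.

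**Corollary 1.3.** *Suppose that $F$ has only one place above $\ell$, and that $\bar\rho$ is modular. Then [BDJ, Conjecture 4.7] holds for $\bar\rho$ as soon as its assertion about Serre weights does.*

That assertion is known for odd $\ell$ under the Taylor–Wiles hypotheses [GK, GLS]. For $F=\mathbb Q$, both it and modularity are known for all odd irreducible $\bar\rho$ ([KW], [BDJ, §3]). Thus the conjecture holds in full over $\mathbb Q$, for every $\ell$ and every $D$.

### 1.2. Some history

Ribet [R2] found the first examples of multiplicity two. Helm [H1] proved the upper bound $2^k$ over $\mathbb Q$, and Manning [Man] obtained the exact value by patching. The factorization of the whole eigenspace was proved by Emerton [Em] for modular curves, under hypotheses on $\bar\rho$. Chojecki and Sorensen [CS] treated certain definite unitary groups in two variables.

Theorem 1.1 contains Ihara's lemma away from $\ell$. For Shimura curves, this was proved by Diamond and Taylor [DT] over $\mathbb Q$ under conditions at $\ell$, and by Manning and Shotton [MS] for $\bar\rho$ with large image.

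### 1.3. Overview of our method

Given Ihara's lemma, the structure of $\pi^D$ at a split place is encoded in the germs at $0$ of its Kirillov functions. Local–global compatibility in characteristic zero bounds these germs from above. Igusa curves supply all the permitted germs, except when $\bar\rho|_{G_v}$ is scalar and $\mathrm{Nm}(v)\equiv1\pmod\ell$. In that case we compare two descriptions of one Hecke module, coming from supersingular points and from Čerednik–Drinfeld uniformization.

Several ideas are borrowed.

- Switching quaternion algebras at two primes is Ribet's method [R1]. Our auxiliary places are a form of Helm's controllable primes [H1].
- The link between supersingular points and $S$-arithmetic groups is Ihara's [Ih]. Passing to a definite algebra at an auxiliary prime is also the starting point of [MS]. We combine these with a theorem and a commutator argument of Prasad and Rapinchuk [PR].
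- Extensions of the Steinberg representation are produced from units on the Drinfeld half-plane, as in the theory of $\mathcal L$-invariants [Das].

### 1.4. What is not proved

The conjecture also predicts that $\pi_\ell$ is a tensor product over the places above $\ell$. We do not prove this. Nor do we compute $\dim\pi_\ell^{K_\ell}$ beyond what follows from known multiplicity one theorems.

### 1.5. Definitions and notation

Put $\mathcal O=W(\mathbb F)$ and $\Lambda=\mathcal O[1/\ell]/\mathcal O$. Let $G_v$ be a decomposition group at $v$ and $G_v'$ its closed commutator subgroup. Class field theory matches uniformizers with the geometric Frobenius $\mathrm{Frob}_v$. For $v\nmid\ell$ the cyclotomic character is then $|\cdot|$; its reduction is $\omega$. We call $\bar\rho$ *Steinberg at $v$* if $\bar\rho|_{G_v}\cong\left(\begin{smallmatrix}\chi&*\\0&\chi\omega^{-1}\end{smallmatrix}\right)$ with $\chi$ unramified. Put $K_v^0=\mathrm{GL}_2(\mathcal O_v)$.

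Fix a real place $\tau$, and consider algebras ramified at all other real places. Call $D$ *indefinite* if it is split at $\tau$, and *definite* otherwise. Let $D(v)$ be obtained from $D$ by changing the invariants at $v$ and $\tau$. We write $\Delta_v$ for the unit group of the quaternion division algebra over $F_v$, and $\Delta_v^1$ for its norm one subgroup.

Let $X_K$ be the Shimura curve (compactified if $D=M_2(\mathbb Q)$) or the Shimura set of level $K$, and put $i=1$ or $0$ accordingly. Define
$$H^D=\varinjlim_K H^i(X_K,\Lambda)_{\bar\rho}.$$
The subscript denotes localization at $T_u=\operatorname{tr}\bar\rho(\mathrm{Frob}_u)$ and $\mathrm{Nm}(u)S_u=\det\bar\rho(\mathrm{Frob}_u)$, for almost all $u$. Let $(R,\mathfrak m)$ be the inverse limit of the universal deformation rings of $\bar\rho$ with finite ramification. Let $(V,\rho)$ be the universal deformation, and $\bar V=V/\mathfrak m V$. We use three standard facts.

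**(A)** A Hecke module on which $T_u^2=(\mathrm{Nm}(u)+1)^2S_u$ for almost all $u$ has zero localization. Otherwise, by Chebotarev, every element of $\bar\rho(G_{F(\zeta_\ell)})$ would have equal eigenvalues. This normal subgroup would then be scalar, forcing $\bar\rho$ to be reducible. We call such modules *Eisenstein*. This applies to vectors fixed by almost all $\mathrm{SL}_2(F_u)$, and to $H^0$ of a Shimura curve.

**(B)** We allow levels $K$ that are open and compact modulo the centre. Call $K$ *small* if its arithmetic groups are torsion-free modulo the centre; this can be arranged by shrinking $K$ at one place. For small $K$, (A) and Hochschild–Serre give $(H^D)^K=H^i(X_K,\Lambda)_{\bar\rho}$. This module is divisible of finite corank.

**(C)** By [Car2, Car3, Tay], $R$ acts on $H^D$. On any finite set of vectors it acts through Hecke operators, so Hecke-equivariant maps are $R$-linear. In the indefinite case $H^D=V\otimes_R\Pi^D$, where $\Pi^D=\operatorname{Hom}_{R[G_F]}(V,H^D)$. In the definite case put $\Pi^D=H^D$. Finally, put
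$$\pi^D=\Pi^D[\mathfrak m].$$
The characteristic zero analogue of $\Pi^D$ is a sum of cuspidal representations $\pi$. For $v\nmid \ell$, the Frobenius-semisimplification of $\rho_\pi|_{G_v}$ is the Langlands parameter of $\pi_v|\det|^{-1/2}$. In particular, $F_v^\times$ acts by $|\cdot|\det\rho$. Identities between operators on our divisible modules can be checked on these $\pi$.

We choose the sign convention for canonical models that gives this normalization. Other conventions differ by duals and twists.

Twisting $\bar\rho$ by a character $\chi$ twists $\pi^D$ by $\chi\circ\mathrm{Nrd}$, and every character $G_v\to\mathbb F^\times$ extends to $G_F$. So we may twist freely when studying one place.

## 2. Local representations

In this section we fix $v\nmid\ell$, put $q=\mathrm{Nm}(v)$, and describe the local factors.

### 2.1. Kirillov models

Let $P=TU$ be the upper triangular Borel subgroup and $a(t)=\operatorname{diag}(t,1)$. Write $\operatorname{Ind}$ for unnormalized induction from $P$, and $\mathrm{St}=\operatorname{Ind}(\mathcal O)/\mathcal O$. Fix a character $\psi:F_v\to\mathcal O^\times$ of conductor $\mathcal O_v$.

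For a smooth representation $M$ of $\mathrm{GL}_2(F_v)$, let $\mathrm{Wh}(M)$ and $J(M)$ be its coinvariants under $(U,\psi)$ and $(U,1)$. Both functors are exact. On our modules, $\mathrm{Wh}$ commutes with $\mathfrak m$-torsion and with Galois invariants, because each vector generates a module of finite length under $R$ and $G_F$.

The *Kirillov function* of $x\in M$ sends $t\in F_v^\times$ to the image of $a(t)x$ in $\mathrm{Wh}(M)$. Call $M$ *nondegenerate* if $M^{\mathrm{SL}_2(F_v)}=0$. The following facts are standard ([Vig, III.1], [EH, §3.1]).

- **(K1)** $\mathrm{Wh}(M)=0$ if and only if $\mathrm{SL}_2(F_v)$ acts trivially. Hence a map to a nondegenerate representation is determined by its effect on $\mathrm{Wh}$.
- **(K2)** If $M$ is nondegenerate, it embeds in the space of $\mathrm{Wh}(M)$-valued functions. The image contains all locally constant functions of compact support, and $J(M)$ is its space of germs at $0$.
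- **(K3)** For a smooth $T$-module $I$ we have $\mathrm{Wh}(\operatorname{Ind}I)=I$. Functions supported on the big cell give the germs $t\mapsto|t|\operatorname{diag}(1,t)y$, for all $y\in I$.

**Lemma 2.1.** *Let $\phi:M_1\to M_2$ be a map of smooth representations that commutes with $U$ and $a(F_v^\times)$. Suppose that $\phi$ is $\mathrm{GL}_2(F_v)$-equivariant on a subrepresentation $M_0$ with $\mathrm{Wh}(M_1/M_0)=0$. Then $\phi$ is $\mathrm{GL}_2(F_v)$-equivariant.*

*Proof.* Fix $x$, and consider the $g\in\mathrm{SL}_2(F_v)$ with $\phi(gx)=g\phi(x)$. If $g,h$ are two of them, then $hx-x\in M_0$ by (K1), so
$$\phi(ghx)=g\phi(hx-x)+g\phi(x)=gh\phi(x).$$
This set contains $U$ and an open subgroup, and these generate $\mathrm{SL}_2(F_v)$. ∎

### 2.2. A relation on Jacquet modules

On a Jacquet module, put $\alpha(t)=|t|^{-1}a(t)$ and $\beta(t)=\det\rho(t)\,\alpha(t)^{-1}$.

**Lemma 2.2.** *Let $\rho$ be a two-dimensional representation of $G_v$ in characteristic zero. Let $\pi(\rho)$ be the associated representation, taken to be the nondegenerate principal series when the Langlands correspondent is a character. For all $g,h$ in the Weil group,*
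$$(\rho(h)-\alpha(h))(\rho(g)-\beta(g))=0\quad\text{on }\rho\otimes J(\pi(\rho)).\tag{2.1}$$
*Consequently (2.1) holds on $V\otimes_RJ(\Pi^D)$ whenever $D$ is split at $v$.*

*Proof.* In the supercuspidal case $J=0$. In the Steinberg case, $\alpha$ and $\beta$ are the characters of the sub and the quotient of $\rho$. If $\rho=\chi_1\oplus\chi_2$ with $\chi_1\neq\chi_2$, then $(\alpha,\beta)$ is $(\chi_1,\chi_2)$ or $(\chi_2,\chi_1)$ on the two eigenlines of $J$.

In the remaining case, after a twist, $\rho=1+n\operatorname{ord}$, $\alpha=1+e\operatorname{ord}$ and $\beta=1-e\operatorname{ord}$. Here $n$ and $e$ commute and have square zero, so $(n-e)(n+e)=0$.

The last assertion follows from (C). ∎

### 2.3. The local factors

At a split place, $\pi_v^D$ is the Emerton–Helm representation $\pi_v$ of [EH, Theorem 5.1.5]. It is nondegenerate, with one-dimensional Whittaker space and scalar endomorphisms. Its socle $\pi_v^{\rm gen}$ is the generic irreducible representation attached to the semisimplification of $\bar\rho|_{G_v}$. By its construction, its Kirillov model is spanned by the reductions of the integral Kirillov functions of $\pi(\rho)$, as $\rho$ runs over the lifts of $\bar\rho|_{G_v}$.

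The next lemma is a uniform version of Helm's description [H2], and includes $\ell=2$.

**Lemma 2.3.** *Suppose $\bar\rho|_{G_v}=\left(\begin{smallmatrix}\chi_1&c\\0&\chi_2\end{smallmatrix}\right)$. Let $\mathcal G$ be the space of $\mathbb F$-valued germs killed by all matrix entries of (2.1) for $\bar\rho$. Then $J(\pi_v)=\mathcal G$. Moreover:*

1. *if $\bar\rho|_{G_v}$ is not scalar, $|\cdot|^{-1}\mathcal G$ is spanned by the matrix coefficients of $\bar V^{G'_v}$;*
2. *if $\bar\rho|_{G_v}$ is scalar, $|\cdot|^{-1}\mathcal G=\chi_1\cdot(\mathbb F\oplus\operatorname{Hom}(F_v^\times,\mathbb F))$.*

*Proof.* The diagonal entries of (2.1) generate the product of the two maximal ideals $\alpha=\chi_1$ and $\alpha=\chi_2$. The remaining entry is
$$(\chi_1(h)-\alpha(h))\,c(g)+c(h)\,(\chi_2(g)-\beta(g)).$$
If $\chi_1\neq\chi_2$, this vanishes at $\alpha=\chi_1$. It vanishes at $\alpha=\chi_2$ exactly when $c$ is a coboundary.

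If $\chi_1=\chi_2$, twist so that both are trivial. The diagonal entries then leave the germs $b+e$, with $b\in\mathbb F$ and $e\in\operatorname{Hom}(F_v^\times,\mathbb F)$. The last condition reads $c(h)e(g)=c(g)e(h)$. This proves (1) and (2).

Lemma 2.2 gives $J(\pi_v)\subseteq\mathcal G$. For the converse we exhibit lifts. If $\chi_1\ne\chi_2$, use the Teichmüller lift when $\bar\rho|_{G_v}$ is split, and a Steinberg lift otherwise. If $\chi_1=\chi_2=1$ and $0\neq e\in\operatorname{Hom}(F_v^\times,\mathbb F)$, choose a character $\chi\equiv1$ with $(\chi-1)/\lambda\equiv e$. One can take $\lambda=\ell$ if $e$ is unramified, and $\lambda=\zeta_\ell-1$ otherwise. Then $\left(\begin{smallmatrix}\chi&(\chi-1)/\lambda\\0&1\end{smallmatrix}\right)$ lifts the extension of class $e$, and $\chi\oplus1$ lifts the trivial representation. Both give the germs $|\cdot|$ and $|\cdot|e$. ∎

At a nonsplit place, $\pi_v^D$ is the following representation $\pi'_v$ of $\Delta_v$. This is the recipe of [BDJ, §4] in our normalization.

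If $\bar\rho|_{G_v}$ is irreducible, $\pi_v'$ is the irreducible reduction of the Jacquet–Langlands transfer of $\pi(\rho)$, for any lift $\rho$. Otherwise put
$$\bar V_1=\{x\in\bar V^{G_v'}:\bar\rho(t)^2x=\omega(t)\det\bar\rho(t)\,x\ \text{ for all }t\in F_v^\times\},$$
with $d\in\Delta_v$ acting as $\bar\rho(\mathrm{Nrd}\,d)$. This space is zero unless $\bar\rho|_{G_v}\cong\left(\begin{smallmatrix}\chi&*\\0&\chi\omega^{-1}\end{smallmatrix}\right)$ for some $\chi$. In that case it is all of $\bar V$ if $\ell=2$, or if $q\equiv\pm1$ and the extension splits; otherwise it is the line $\chi$.

We put $\pi_v'=\bar V_1$, with one exception. If $\ell$ is odd, $q\equiv-1$ and the extension is nonsplit, then $\pi'_v$ is the unique nonsplit extension of $\chi\omega\circ\mathrm{Nrd}$ by $\chi\circ\mathrm{Nrd}$.

## 3. Bad reduction

In this section we collect the geometric input. Throughout, $D$ is split at $v\nmid\ell$.

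### 3.1. Igusa curves and supersingular points

Let $D$ be indefinite, and put $\mathcal I=(V\otimes_R\mathrm{Wh}_v\Pi^D)^{G_v'}$. Make $\mathcal I$ a $T$-module by letting the centre act naturally and $\operatorname{diag}(1,t)$ act as $\rho(t)$.

**Proposition 3.1.** *There is an exact sequence*
$$0\to(\Pi^{D(v)})^{\Delta_v^1}\to\operatorname{Ind}\mathcal I\to(H^D)^{G_v'}\to0,$$
*equivariant for $R$ and $D^\times(\mathbb A_f)$. On the first term, $g\in\mathrm{GL}_2(F_v)$ acts as an element of reduced norm $\det g$. The last map is $G_v$-equivariant and induces the identity on Whittaker spaces.*

*Proof.* Take $K=K(v^n)K^v$ with $K^v$ sufficiently small. Let $F_n/F_v^{\rm nr}$ be the class field with group $(\mathcal O_v/v^n)^\times$. Carayol [Car1] constructs a regular proper model of $X_K$ over $\mathcal O_v$. Over $\mathcal O_v^{\rm nr}$, each of its connected components has field of constants $F_n$. So the normalization of its base change to the integers of $F_n$ is a disjoint union of copies of these components, and is again regular. Let $Y$ be its special fibre.

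In the limit over $K$, we have the following description ([Car1, §§9–11], [Car2, §§4–6]; see [KM, Buz] for $F=\mathbb Q$).

- The functions on the supersingular set are the forms on $D(v)$ invariant under $\Delta_v^1$, with the stated action.
- The complement is a disjoint union of irreducible Igusa curves, indexed by the connected components and by $\mathbb P^1(F_v)$. Its $H^1_c$ is therefore induced from a $P$-module $I$.
- The group $U$ acts trivially on $I$. An element of the Weil group with image $t\in F_v^\times$ acts on $I$ as $\operatorname{diag}(1,t)$. This is the congruence relation.

Localize everything at $\bar\rho$. Since $H^0(Y)$ is Eisenstein, excision gives
$$0\to(\Pi^{D(v)})^{\Delta_v^1}\to\operatorname{Ind}I\to H^1(Y,\Lambda)_{\bar\rho}\to0.$$
By proper base change and purity, $H^1(Y,\Lambda)$ injects into $H^1(X_K\otimes F_n,\Lambda)$. The cokernel embeds in a sum of copies of $\Lambda(-1)$ indexed by the irreducible components of $Y$, and this sum is Eisenstein. By (A) and Hochschild–Serre, the localization of $H^1(X_K\otimes F_n,\Lambda)$ is the module of $\operatorname{Gal}(\bar F_v/F_n)$-invariants in $(H^D)^K$.

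The limit of the last term of the sequence is thus $(H^D)^{G_v'}$. Applying $\mathrm{Wh}$ identifies $I$ with $\mathcal I$. ∎

### 3.2. Čerednik–Drinfeld uniformization

Now let $D$ be definite, and fix a sufficiently small level $K^v$ away from $v$. Put
$$\Sigma=(\Pi^D)^{K^vF_v^\times},\qquad M=(\Pi^{D(v)})^{K^v\Delta_v}.$$
By the Čerednik–Drinfeld theorem [BZ, Var], the curve for $D(v)$ of level $K^v\Delta_v$ is, over $F_v$, a union $\bigsqcup\Gamma_j\backslash\Omega$ of Mumford curves. Here $\Omega$ is the Drinfeld half-plane and the $\Gamma_j\subset\mathrm{PGL}_2(F_v)$ are torsion-free cocompact lattices. The module $\Sigma$ is the localized space of smooth functions on $\bigsqcup\Gamma_j\backslash\mathrm{PGL}_2(F_v)$.

Let $C^0=\Sigma^{K_v^0}$ and $C^1$ be the localized $\Lambda$-valued cochains of the dual graph. The coboundary $d$ and boundary $\partial$ satisfy $\partial d=q+1-T_v$. Put
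$$A=C^1/dC^0,\qquad B=\ker\partial=\operatorname{Hom}_{\mathrm{GL}_2(F_v)}(\mathrm{St},\Sigma).$$
Both are divisible. The natural map $n:B\to A$ is surjective, with kernel of finite length. The cohomology of Mumford curves and the Picard–Lefschetz formula [SGA7, IX] give an exact sequence
$$0\to A\to V\otimes_RM\xrightarrow{\ p\ }B(-1)\to0.\tag{3.1}$$
Here $G_v$ acts trivially on $A$ and $B$. A generator $\sigma$ of the $\ell$-part of tame inertia satisfies $\sigma-1=n\circ p$, up to a unit.

**Lemma 3.2.** *Suppose $q\equiv1\pmod\ell$. There is a nondegenerate extension*
$$0\to\mathrm{St}\otimes\mathbb F\to\mathcal E\to\operatorname{Hom}(F_v^\times,\mathbb F)\to0,$$
*with trivial action on the quotient, which has the following property. If $x\in V\otimes_RM$ is killed by $\ell$ and fixed by $G_v$, then $p(x):\mathrm{St}\to\Sigma$ extends to $\mathcal E$.*

*Proof.* Let $\Omega_r$ be the standard affinoids exhausting $\Omega$, over $F_v$. They have trivial Picard group, and the groups $H^1(\Omega_r,\mu_\ell)=\mathcal O(\Omega_r)^\times/\ell$ are finite. Put $\mathcal E=\varinjlim\operatorname{Hom}(\mathcal O(\Omega_r)^\times,\mathbb F)$, a smooth representation. The description of units modulo constants by harmonic cochains [FvdP] gives the exact sequence.

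Since $\mathrm{St}\otimes\mathbb F$ is nondegenerate, an $\mathrm{SL}_2(F_v)$-fixed vector $\lambda$ of $\mathcal E$ is determined by its image in the quotient. It is therefore $\mathrm{GL}_2(F_v)$-fixed. For the coordinate $z$ we get $\lambda(t)=\lambda(tz)-\lambda(z)=0$ for all $t\in F_v^\times$. Thus $\lambda=0$.

By (A) and Hochschild–Serre, $x$ descends to a class on the curve over $F_v$. Note that $\mu_\ell\subset F_v$. Pulling the class back to $\Omega$ gives a $\Gamma_j$-invariant linear form on $\mathcal E$ for each $j$. These forms define the required map $\mathcal E\to\Sigma$. ∎

## 4. Ihara's lemma

Call $w\nmid\ell$ *auxiliary* if $\bar\rho$ is unramified at $w$ and $\bar\rho(\mathrm{Frob}_w)$ is nonscalar with eigenvalues $1$ and $\mathrm{Nm}(w)$. For such $w$, the centre $F_w^\times$ acts trivially on $\pi^D$.

The auxiliary places include almost all places with Frobenius in a certain conjugacy class of a finite Galois extension. For odd $\ell$, take the class of a complex conjugation. For $\ell=2$, take an element of order two in the image of $\bar\rho$. One exists because groups of odd order have no irreducible representation of dimension two.

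**Theorem 4.1.** *If $D$ is split at a finite place $u$, then $(\Pi^D)^{\mathrm{SL}_2(F_u)}=0$.*

*Proof.* If $D$ is definite, strong approximation shows that an invariant form factors through the reduced norm, so (A) applies. Let $D$ be indefinite. For a finite set $S$ of split places, let $Y_S\subseteq\pi^D$ be the subspace fixed by $\mathrm{SL}_2(F_{u'})$ for all $u'\in S$. Suppose that $Y_{\{u\}}^K\neq0$ for some compact level $K$.

*Step 1: adding one place.* Suppose $S\neq\varnothing$ and $Y_S^K\ne0$. Let $w\notin S$ be an auxiliary place at which $D$ is split and $K_w=K_w^0$. We claim that $Y^K_{S\cup\{w\}}\neq0$.

If $\mathrm{Wh}_w(Y_S^{K^w})=0$, this follows from (K1). Otherwise, choose a nonzero $G_w$-fixed vector $x\in\bar V\otimes\mathrm{Wh}_w(Y_S^{K^w})$. It lies in the module $\mathcal I$ of Proposition 3.1 at $w$, and it is fixed by $T$. So the constant function with value $x$ belongs to $\operatorname{Ind}\mathcal I$.

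This function is killed by $\mathfrak m$. It is fixed by $K$, by $\mathrm{GL}_2(F_w)$, and by $\mathrm{SL}_2(F_{u'})$ for $u'\in S$. By the definite case, it does not lie in $\Pi^{D(w)}$. Its image in $H^D$ is therefore a nonzero vector of $\bar V\otimes Y^K_{S\cup\{w\}}$, proving the claim.

Since $(\pi^D)^K$ is finite-dimensional, we obtain $0\neq y\in H^D[\mathfrak m]$ fixed by $\mathrm{SL}_2(F_w)$ for all $w$ in a set $Q$ of split places containing almost all auxiliary places.

*Step 2: the congruence kernel.* Let $\mathbf G=\mathrm{SL}_1(D)$. Theorem B of [PR] says that the $Q$-arithmetic subgroups of $\mathbf G(F)$ have the congruence subgroup property. Its hypotheses are that $Q$ contains no anisotropic place, that $Q$ almost contains a Frobenius class, and that the Margulis–Platonov conjecture holds. The last is known for $\mathbf G$ [PlR, Chapter 9].

Let
$$1\to C\to\widehat{\mathbf G}\to\mathbf G(\mathbb A_f)\to1$$
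be the completion of $\mathbf G(F)$ for the ordinary arithmetic topology. Let $N$ be the preimage of the restricted product $\mathbf G(\mathbb A_Q)$.

We claim that every continuous homomorphism $f:N\to\mathbb F_\ell$ is zero. Each $\mathrm{SL}_2(F_w)$ is perfect, so $f$ is determined by $f|_C$. Hence $f$ is invariant under conjugation by a compact open subgroup $\mathcal U\subset\widehat{\mathbf G}$. Shrink $\mathcal U$ so that $f(N\cap\mathcal U)=0$, and extend $f$ to $N\mathcal U$ trivially on $\mathcal U$. The group $\mathbf G(F)\cap N\mathcal U$ is $Q$-arithmetic, so $f$ vanishes on a $Q$-congruence subgroup. The closure of that subgroup contains $N$, proving the claim.

*Step 3: conclusion.* The limit of the groups $H^1(\,\cdot\,,\mathbb F)$ of the neutral components of the $X_K$ embeds in $\operatorname{Hom}_{\rm cts}(C,\mathbb F)$. The group $\mathbf G(\mathbb A_f)$ acts by conjugation. So $y$ gives an $N$-invariant homomorphism $y_0:C\to\mathbb F$.

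Let $g\in\widehat{\mathbf G}$ lift an element with trivial components in $Q$. Then $h\mapsto y_0(ghg^{-1}h^{-1})$ is a continuous homomorphism on $N$, hence zero by Step 2. Taking $h\in C$ shows that $g$ fixes $y_0$. Thus all of $\mathbf G(\mathbb A_f)$ fixes $y_0$.

The same argument applies to every translate of $y$, and $D^\times(\mathbb A_f)$ permutes the components transitively. So $\mathbf G(\mathbb A_f)$ fixes $y$, contradicting (A). ∎

Write $B_v(-)=\operatorname{Hom}_{\mathrm{GL}_2(F_v)}(\mathrm{St},-)$.

**Corollary 4.2.** *Let $D$ be indefinite and split at $v\nmid\ell$. There are isomorphisms, equivariant for $R$ and for the adelic group away from $v$,*
$$(\Pi^{D(v)})^{\Delta_v^1}\cong\mathcal I^{T\cap\mathrm{SL}_2},\qquad(\Pi^{D(v)})^{\Delta_v}\cong(V\otimes_RB_v\Pi^D)^{G_v}.$$
*In the first, $d\in\Delta_v$ acts as $\rho(\mathrm{Nrd}\,d)$. In particular, $(\pi^{D(v)})^{\Delta_v^1}\cong\bar V_1\otimes\mathrm{Wh}_v\pi^D$.*

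*Proof.* By Theorem 4.1, the kernel in Proposition 3.1 is exactly $(\operatorname{Ind}\mathcal I)^{\mathrm{SL}_2(F_v)}$. Evaluation at $1$ identifies this with $\mathcal I^{T\cap\mathrm{SL}_2}$.

It follows that $(\Pi^{D(v)})^{\Delta_v}\cong\mathcal I^T$. An element of $\mathcal I^T$ gives a Galois-invariant map $\operatorname{Ind}(\mathcal O)\to H^D$ that kills the constants. Conversely, a Galois-invariant map $\mathrm{St}\to H^D$ is determined by its effect on $\mathrm{Wh}$, which is an element of $\mathcal I^T$. ∎

## 5. The factorization

The main result of this section is the following.

**Theorem 5.1.** *Let $D$ be split at $v\nmid\ell$, and put $W_v=\mathrm{Wh}_v\pi^D$. There are equivariant isomorphisms*

(a) $\pi^D\cong\pi_v\otimes W_v$;

(b) $\pi^{D(v)}\cong\pi'_v\otimes W_v$.

We first note a consequence of (a). If $\bar\rho$ is unramified at $v$, then
$$(\pi^D)^{K_v^0}\xrightarrow{\ \sim\ }W_v.\tag{5.1}$$
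Indeed, $T_v$ and $S_v$ act on the left side by scalars. The Hecke recursion then shows that a spherical Kirillov function is determined by its value at $1$, which gives injectivity. An unramified lift provides a spherical vector of $\pi_v$ with value $1$ there, which gives surjectivity.

*Proof that Theorem 5.1 implies Theorem 1.1.* Let $D_0$ agree with $D$ above $\ell$ and be split at all other finite places. Let $S$ be a finite set of places prime to $\ell$, containing those at which $\bar\rho$ ramifies, and put $K^S=\prod_{v\notin S,\,v\nmid\ell}K_v^0$. Part (a) gives
$$(\pi^{D_0})^{K^S}\cong\pi_\ell\otimes\bigotimes_{v\in S}\pi_v,$$
where $\pi_\ell$ is the iterated Whittaker space. By (5.1), $\pi_\ell$ is independent of $S$, and these isomorphisms are compatible as $S$ grows. This proves the factorization for $D_0$, and $\pi_\ell$ is admissible because $\pi^{D_0}$ is. Applying (b) at each place $v\nmid\ell$ ramified in $D$ gives the factorization for $D$, with the same $\pi_\ell$.

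We may choose a definite algebra $D_1$ with the given behaviour above $\ell$, ramified at no other finite place except possibly one auxiliary place $w$. Since $(\pi_w')^{\Delta_w}$ is a line, $\pi_\ell$ can be recovered from $\pi^{D_1}$. So it does not depend on $\tau$.

It remains to show that $\pi_\ell\neq0$. By modularity, $\pi^{D_1}\neq0$ for one such $D_1$, with some behaviour above $\ell$. At each $v\mid\ell$ split in $D_1$, choose an affine generic character of the pro-$\ell$ Iwahori subgroup. It has values in $\mu_\ell$, and any irreducible representation containing it is supercuspidal [GR]. At small level, the forms of this type reduce onto the mod $\ell$ forms invariant under these pro-$\ell$ groups. Those have nonzero localization at $\bar\rho$. So $\bar\rho$ has an automorphic lift that is square-integrable at every place above $\ell$. By Jacquet–Langlands, $\pi^{D_0}\neq0$ for every choice of behaviour above $\ell$. ∎

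For Corollary 1.2, note that when $\bar\rho$ is Steinberg at $v$, the invariants of $\pi_v'$ under the maximal compact subgroup are the inertia invariants of $\bar V_1$. They have dimension two exactly when $\bar\rho$ is unramified at $v$ and $\bar\rho(\mathrm{Frob}_v)^2$ is scalar, and dimension one otherwise. Corollary 1.3 is immediate.

We now prove Theorem 5.1. In §§5.1–5.3, $D$ is indefinite and $W=W_v$.

### 5.1. Locally irreducible representations

Suppose $\bar\rho|_{G_v}$ is irreducible. By (C), all irreducible subquotients at $v$ of $\Pi^D$ and $\Pi^{D(v)}$ are isomorphic to $\pi_v$ and $\pi_v'$ respectively. Twist so that a uniformizer $\varpi\in F_v^\times$ acts trivially on $\pi^D$ and $\pi^{D(v)}$.

Let $\mathcal M$ be the Lubin–Tate tower modulo $\varpi^{\mathbb Z}$. By [Dat, Théorème 4], the supercuspidal part of its cohomology lies in degree one and is a direct sum of modules
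$$\mathcal P\otimes_{\mathcal R}\mathcal P'\otimes_{\mathcal R}\mathcal S.$$
Here $\mathcal R$ is a finite local $\mathcal O$-algebra. The three factors are the universal deformations over $\mathcal R$, with $\varpi$-normalization, of irreducible representations of $\mathrm{GL}_2(F_v)$, $\Delta_v$ and the Weil group. Moreover, $\mathcal P'$ is a projective envelope. Sign conventions only replace these factors by duals and twists.

The supersingular tube of our curve is uniformized by the Lubin–Tate tower, and the cohomology of its complement is parabolically induced [Car1, Car2]. Therefore
$$(H^D)^\varpi\cong\big(H^1_c(\mathcal M,\mathcal O)_{\rm sc}\otimes(\Pi^{D(v)})^\varpi\big)_{\Delta_v},$$
and only one of Dat's summands contributes. Put $N=(\mathcal P'\otimes\pi^{D(v)})_{\Delta_v}$. By projectivity and flatness, taking $\mathfrak m$-torsion gives
$$\bar V\otimes\pi^D\cong\mathcal P\otimes_{\mathcal R}\mathcal S\otimes_{\mathcal R}N.$$

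Since $\mathcal R$ is generated by traces, the group algebra of the Weil group surjects onto $\operatorname{End}_{\mathcal R}(\mathcal S)$. The annihilator of $\bar V$ kills the left side, so $\mathfrak m_{\mathcal R}N=0$. Hence $\pi^D\cong\pi_v\otimes N$, and $N\cong W$.

At each finite level away from $v$, the length of $N$ is the length of $\pi^{D(v)}$. As $\mathfrak m_{\mathcal R}N=0$, the space $N$ is also the multiplicity space of the cosocle of $\pi^{D(v)}$. So $\pi^{D(v)}$ is semisimple and isomorphic to $\pi_v'\otimes N$. This proves (a) and (b).

### 5.2. The split factor

Suppose $\bar\rho|_{G_v}=\left(\begin{smallmatrix}\chi_1&c\\0&\chi_2\end{smallmatrix}\right)$. By Theorem 4.1, $\pi^D$ is nondegenerate. By Lemma 2.2,
$$J(\pi^D)\subseteq\mathcal G\otimes W.\tag{5.2}$$

We have $\mathcal I[\mathfrak m]=\bar V^{G'_v}\otimes W$. Apply Proposition 3.1 to the line $\chi_1\subset\bar V$, and compose with a linear form on $\bar V$ that is nonzero on this line. This gives a map
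$$\operatorname{Ind}(\chi_2\omega\otimes\chi_1)\otimes W\to\pi^D\tag{5.3}$$
inducing the identity on $\mathrm{Wh}$. Its kernel is exactly the space of $\mathrm{SL}_2(F_v)$-invariants. So $\pi^D$ contains $\pi_v^{\rm gen}\otimes W$.

If equality holds in (5.2), then (K2) identifies the Kirillov models of $\pi^D$ and $\pi_v\otimes W$. Lemma 2.1, applied to $\pi_v^{\rm gen}\otimes W$, then proves (a). We check equality in two cases now.

- Suppose $\bar\rho|_{G_v}$ is not scalar. By Proposition 3.1 and (K3), $t\mapsto|t|\bar\rho(t)y$ is a germ of $\bar V\otimes\pi^D$ for every $y\in\bar V^{G_v'}\otimes W$. These give all of $\mathcal G\otimes W$, by Lemma 2.3(1).
- Suppose $\bar\rho|_{G_v}$ is scalar and $q\not\equiv1$. Then (5.3) is injective. The Jacquet module of the induced representation has dimension $2=\dim\mathcal G$.

The scalar case with $q\equiv1$ is treated in §5.5.

### 5.3. The nonsplit factor

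We prove (b) when $\bar\rho|_{G_v}$ is reducible. Write $\Pi'=\Pi^{D(v)}$ and $\pi'=\pi^{D(v)}$. Corollary 4.2 gives $(\pi')^{\Delta^1_v}\cong\bar V_1\otimes W$. Outside the exceptional case of §2.3, it therefore suffices to show that $\Delta_v^1$ acts trivially on $\pi'$. We may assume $\Pi'\neq0$.

An irreducible lift of $\bar\rho|_{G_v}$ must be scalar on wild inertia, since otherwise its reduction would be irreducible. Up to twist, it is therefore induced from a tame character $\theta$ of the unramified quadratic extension, with $\theta^{q-1}$ nontrivial of $\ell$-power order on units. This requires $\ell\mid q+1$. So if $\ell\nmid q+1$, only characters of $\Delta_v$ occur in characteristic zero, and we are done.

Suppose $\ell\mid q+1$. After a twist, $\bar\rho|_{G_v}$ is an extension of $\omega^{-1}$ by $1$. The maximal compact subgroup of $\Delta_v$ then acts on $\Pi'$ through the Sylow $\ell$-subgroup $\langle s\rangle$ of $\mathbb F_{q^2}^\times$, and $\Delta_v^1$ acts through $\langle s^{q-1}\rangle$. Let $\sigma$ be an element of inertia corresponding to $s$. Checking on characters and on the two-dimensional tame representations of $\Delta_v$ gives
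$$s+s^q=\operatorname{tr}\rho(\sigma)\quad\text{on }\Pi'.$$
If $\ell=2$, this says that $s^q=s$ on $\pi'$, as required.

Now let $\ell$ be odd, and put $\Sigma=(\Pi')^{K^vF_v^\times}$ with $K^v$ small. Then $\Delta_v$ acts through the dihedral group generated by $s$ and a uniformizer. This group acts freely on the underlying Shimura set. So $\Sigma^s$ is divisible and $\Sigma$ is cohomologically trivial for $\langle s\rangle$.

Decompose $\Sigma=\Sigma_+\oplus\Sigma_-$ under the uniformizer. The operator $b=s-s^{-1}$ exchanges the two summands, and its kernel is $\Sigma^s$.

Diagonalize a Frobenius lift on $V$, with eigenvalues congruent to $1$ and $-1$, in that order. Let $X,Y\in R$ be the upper and lower off-diagonal entries of $\rho(\sigma)-\rho(\sigma)^{-1}$. On each automorphic representation occurring in $\Sigma$, the diagonal entries vanish and $b^2=XY$. Moreover:

- on the trivial character of $\Delta_v$, we have $X\neq0$ and $Y=0$;
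- on the unramified quadratic character, we have $X=0$ and $Y\ne0$;
- on the two-dimensional representations, we have $XY\neq0$.

Hence $X$ is surjective on $\Sigma_+$ and kills $\Sigma_-^s$.

Suppose $x\in\Sigma_+$ and $Yx=0$. Write $x=Xx'$ with $x'\in\Sigma_+$. Then $b^2x'=Yx=0$, so $bx'\in\Sigma_-^s$, and therefore $bx=Xbx'=0$. This argument and its mirror image show that
$$\Sigma_+[Y]\subseteq\Sigma^s,\qquad\Sigma_-[X]\subseteq\Sigma^s.$$
If $\bar\rho|_{G_v}$ is split, then $X,Y\in\mathfrak m$. So $s$ acts trivially on $\pi'$, as required.

Otherwise we are in the exceptional case, with $X$ a unit and $Y\in\mathfrak m$. Then $\Sigma_-^s=0$, so $b$ is injective on $\Sigma_-$, and $\pi_+'=(\pi')^{\Delta_v^1}\cong W$. The norm of $\langle s\rangle$ kills $\pi'_+$, since it acts there as a power of $\ell$. By cohomological triviality, $\pi'_+\subseteq b\Sigma_-$ at each level. Thus $b:\pi'_-\to\pi'_+$ is an isomorphism, and $b\pi'_+=0$. Since $s=1+b/2$ on $\pi'$, we conclude that $\pi'\cong\pi_v'\otimes W$.

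### 5.4. Changing the algebra at an auxiliary place

**Proposition 5.2.** *Let $D$ be definite or indefinite, and split at an auxiliary place $w$. There are isomorphisms, equivariant for $R$ and for the adelic group away from $w$,*
$$(\Pi^{D(w)})^{\Delta_w}\cong B_w\Pi^D,\qquad(\pi^{D(w)})^{\Delta_w}\cong(\pi^D)^{K_w^0}.$$

*Proof.* Let $g\in G_w$ lift Frobenius and put $q=\mathrm{Nm}(w)$. As $\bar\rho(g)$ is not scalar, $V$ has a basis of the form $e,ge$.

Suppose $D$ is indefinite, and put $B=B_w\Pi^D$. By (K1) and (K2), $B$ embeds in $J(\Pi^D)$, with $\alpha=1$ and $\beta=|\cdot|^{-1}$ on its image. So (2.1) shows that $(g-q)(e\otimes b)$ is $G_w$-fixed for every $b\in B$. Thus the $ge$-coordinate maps $(V\otimes B)^{G_w}$ onto $B$. It is injective, because no nonzero vector $e\otimes b$ is fixed by $g$. Corollary 4.2 now gives the first isomorphism. The second follows from §§5.2–5.3 at $w$ and (5.1), since $(\pi_w')^{\Delta_w}$ is a line.

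Suppose $D$ is definite, and use (3.1) at $w$. The map $M\to B$, $m\mapsto p(e\otimes m)$, is surjective because $p(ge\otimes m)=q\,p(e\otimes m)$. It is injective because $g$ fixes $A$. This is the first isomorphism.

In particular, $p$ maps $\bar V\otimes M[\mathfrak m]$ onto $B[\mathfrak m]$. Inertia acts trivially on the source, so $n$ kills $B[\mathfrak m]$. That is, $B[\mathfrak m]\subseteq dC^0$. The map $d$ is injective by Theorem 4.1, and $\partial d$ kills $C^0[\mathfrak m]$. Hence $d:C^0[\mathfrak m]\to B[\mathfrak m]$ is bijective, which gives the second isomorphism. ∎

### 5.5. The scalar case

Let $D$ be indefinite, with $\bar\rho|_{G_v}$ scalar and $q\equiv1$. Twist so that $\bar\rho|_{G_v}$ is trivial. Choose an auxiliary place $w$ at which $D$ is split, and a small level away from $v$ and $w$. All modules below are taken at this level. Put
$$\Sigma=(\Pi^{D(w)})^{\Delta_wF_v^\times},\qquad B=B_v\Sigma,\qquad M=(\Pi^{D(v)(w)})^{\Delta_v\times\Delta_w},\qquad M'=(V\otimes_RB)^{G_v}.$$

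We relate $M$ and $M'$ in two ways. First, they are isomorphic as $R$-modules:
$$M\cong B_w\big((\Pi^{D(v)})^{\Delta_v}\big)\cong(V\otimes B_vB_w\Pi^D)^{G_v}\cong M'.\tag{5.4}$$
The three steps are Proposition 5.2 for $D(v)$, Corollary 4.2 at $v$, and Proposition 5.2 for $D$.

Second, $D(w)$ is definite and split at $v$, so we have the sequence (3.1). Since $\det\rho=|\cdot|^{-1}$ on $B$, its map $p$ is adjoint to a map
$$f:M\to\operatorname{Hom}_{R[G_v]}(V,B(-1))=M'.$$

**Lemma 5.3.** *The map $f$ is an isomorphism.*

*Proof.* Let $M_0=\ker f$, so that $V\otimes M_0\subseteq A$. Then $\sigma-1$ kills $V\otimes M_0$. Every automorphic representation contributing to $M$ has nonzero monodromy at $v$, so $M_0$ has finite length. By (5.4), $M$ and $M'$ are divisible of the same corank. Hence $M'\cong M/M_0$.

For an $R$-module $N$ of finite corank, let $\delta(N)$ be the length of $\ker(\sigma-1\mid V\otimes N)$ modulo its maximal divisible submodule. Recall that $\sigma-1=n\circ p$ up to a unit, that $n$ is surjective, and that $A$ is divisible.

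On $V\otimes M$, the kernel of $\sigma-1$ is $p^{-1}(\ker n)$. So $\delta(M)=\operatorname{length}(\ker n)$.

On $V\otimes(M/M_0)$, the kernel is $p^{-1}\big(n^{-1}(V\otimes M_0)\big)/(V\otimes M_0)$. Its maximal divisible submodule is $A/(V\otimes M_0)$. So
$$\delta(M')=\operatorname{length}(\ker n)+2\operatorname{length}(M_0).$$
By (5.4), $\delta(M)=\delta(M')$. Therefore $M_0=0$. ∎

As $\bar\rho|_{G_v}$ is trivial, the lemma gives $M[\mathfrak m]=\operatorname{Hom}(\bar V,B[\mathfrak m])$. So every $b\in B[\mathfrak m]$ is $p(x)$ for some $x\in\bar V\otimes M[\mathfrak m]$, and this $x$ is fixed by $G_v$. By Lemma 3.2, $b$ extends to a map $\mathcal E\to\Sigma$. The extension is unique by (K1) and Theorem 4.1, so it is killed by $\mathfrak m$.

By Proposition 5.2, every map $\mathrm{St}\to(\pi^D)^{K_w^0}$ therefore extends to $\mathcal E$. Letting $w$ and the level vary, the same holds for every map $\mathrm{St}\to\pi^D$. By (5.3), $\pi^D$ contains $\mathrm{St}\otimes W$, so we obtain a map $\mathcal E\otimes W\to\pi^D$. It is injective, because $\mathcal E$ is nondegenerate and the map is the identity on $\mathrm{Wh}$.

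Finally, $\dim J(\mathcal E)=3=\dim\mathcal G$. So equality holds in (5.2), and Theorem 5.1 is proved for indefinite $D$.

### 5.6. Definite algebras

Let $D$ be definite and split at $v$. Let $w\neq v$ be an auxiliary place at which $D$ is split. Then $D(w)$ is indefinite. By Proposition 5.2 and the indefinite case, $(\pi^D)^{K_w^0}$ is a direct sum of copies of $\pi_v$.

Every vector of $\pi^D$ is fixed by $K^0_w$ for almost all $w$. So the evaluation map
$$\pi_v\otimes\operatorname{Hom}(\pi_v,\pi^D)\to\pi^D$$
is an isomorphism. Applying $\mathrm{Wh}$ proves (a), at every split place prime to $\ell$.

For (b), fix one such $w$. Then
$$\begin{aligned}
\pi^{D(v)}&\cong\pi_w\otimes(\pi^{D(v)(w)})^{\Delta_w}\\
&\cong\pi_w\otimes\pi'_v\otimes\mathrm{Wh}_v\big((\pi^{D(w)})^{\Delta_w}\big)\\
&\cong\pi_v'\otimes\mathrm{Wh}_v\big(\pi_w\otimes(\pi^D)^{K^0_w}\big)\;\cong\;\pi_v'\otimes W_v.
\end{aligned}$$
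The first isomorphism uses (a) for $D(v)$ at $w$, together with (5.1) and Proposition 5.2. The second is (b) for the indefinite algebra $D(w)$. The third is Proposition 5.2, and the last is (a) for $D$ at $w$. This completes the proof of Theorem 5.1, and with it the proof of Theorem 1.1. ∎
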